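# The Sobolev trace equation: classification of all positive solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1<p<n$ we prove that all positive solutions of the Euler–Lagrange equation of the sharp Sobolev trace inequality are extremals. No assumption is made on energy, boundedness or behaviour at infinity. The theorem allows an anisotropic norm and a critical interior term of either sign, in the optimal range of coefficients. The same proof removes the finite-energy hypothesis from the Ciraolo–Figalli–Roncoroni theorem in convex cones. We also deduce a Schoen-type Harnack inequality at the boundary. The main new tool is a cutoff function evaluated at the centre of the bubble that osculates the solution.

## 1. Introduction

Let $n\ge2$ and $1<p<n$, and put
$$q=\frac p{p-1},\quad \alpha=\frac{n-p}p,\quad \gamma=\frac{n-p}{p-1},\quad p^*=\frac{np}{n-p},\quad p_*=\frac{(n-1)p}{n-p}.$$
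Let $H$ be a norm on $\mathbb R^n$ that is smooth, with $D^2(H^2)>0$, away from the origin. Let $H_0$ be the dual norm and $a=\nabla(H^p/p)$. For the Euclidean norm, $\operatorname{div}a(\nabla u)=\Delta_pu$. Given an open convex set $\Omega$ with outer normal $\nu$, and $c,d\in\mathbb R$, we study
$$-\operatorname{div}a(\nabla u)=d\,u^{p^*-1}\ \text{ in }\Omega,\qquad a(\nabla u)\cdot\nu=c\,u^{p_*-1}\ \text{ on }\partial\Omega. \tag{1}$$
A *solution* is a function $u\ge0$, $u\not\equiv0$, that lies in $W^{1,p}(\Omega\cap B_R)$ for every $R$ and satisfies (1) weakly, with test functions in $C_c^\infty(\mathbb R^n)$. The *bubbles* are
$$U_{\lambda,x_0}(x)=\left(\frac{\alpha\lambda}{\frac d{p^*}+\frac1q\lambda^qH_0(x-x_0)^q}\right)^{\alpha},\qquad\lambda>0 .$$

On $\mathbb R^n_+=\{x_n>0\}$, the case $d=0$, $c=1$ is the Euler–Lagrange equation of the sharp trace inequality [7, 15]. Other values of $c$ and $d$ arise from the Sobolev inequalities with a trace constraint [14]. Escobar [7] asked, for $p=2$, whether every positive solution of the trace equation is a bubble.

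### Previous results

*Half-space, $p=2$, Euclidean norm.* The problem was solved by Li–Zhu [12], B. Ou [17] and Chipot–Shafrir–Fila [4]. Their proofs use the Kelvin transform, which is not available for other $p$ or $H$.

*Half-space, $p\ne2$.* Zhou [24] classified the solutions of **finite energy** for the Euclidean norm, when $d=0$, $c=1$ or $d>0$, $c=\pm1$. To my knowledge this is the best previous result for $c\neq0$.

*Whole space.* The unrestricted classification is due to Caffarelli–Gidas–Spruck [1] for $p=2$. After partial results, including [2, 18], Zhang [23] recently proved it for all $p$, and Le [9] treated anisotropic norms.

*Convex cones, $c=0$.* Ciraolo–Figalli–Roncoroni [6] classified the finite-energy solutions. Chen–Dai–Gui–Luo [3] removed the energy hypothesis for the Euclidean norm and $p>(n+1)/3$. J. Li [10] proved a finite-energy rigidity theorem on manifolds with convex boundary.

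### New results

We write $t_\pm=\max\{\pm t,0\}$ and $B_R^+=B_R\cap\mathbb R^n_+$.

**Theorem 1.** *Let $\Omega=\mathbb R^n_+$, $1<p<n$, $c,d\in\mathbb R$, and*
$$\Lambda=\frac d{p^*}+\frac1q\Big(\frac{c_+}{H(e_n)}\Big)^q .$$

1. *If $\Lambda>0$, the solutions of (1) are exactly the bubbles $U_{\lambda,x_0}$ with $\lambda\,x_0\cdot e_n=-c$.*
2. *If $\Lambda<0$, there is no solution.*

In particular, every positive $p$-harmonic function in $\mathbb R^n_+$ with $|\nabla u|^{p-2}\partial_nu=-u^{p_*-1}$ on the boundary has the form
$$u(x)=\gamma^{\alpha}\left(\frac{\ell^{2/p}}{|x'-y|^2+(x_n+\ell)^2}\right)^{\gamma/2},\qquad \ell>0,\ y\in\mathbb R^{n-1}.$$

The value $\Lambda=0$ must be excluded, because it admits solutions that are not bubbles. Let $B\ge0$ satisfy $B^{p-1}H(e_n)^p=|c|$. If $\Lambda=0$, then either $d=0\ge c$ and $1+Bx_n$ is a solution, or $d<0<c$ and $\alpha^\alpha(1+Bx_n)^{-\alpha}$ is a solution. We do not classify the solutions in this borderline case.

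**Theorem 2.** *Let $\Omega\subset\mathbb R^n$ be any open convex set, $1<p<n$, $d>0$ and $c=0$. Then (1) has a solution if and only if $\Omega$ is a cone. The solutions are exactly the bubbles $U_{\lambda,x_0}$ for which $\Omega-x_0$ is invariant under dilations.*

For $\Omega=\mathbb R^n$ this gives a short new proof of the whole-space classification.

**Theorem 3.** *Let $u\ge0$ solve $\Delta_pu=0$ in $B_{3R}^+$, with $|\nabla u|^{p-2}\partial_nu=-u^{p_*-1}$ on the flat boundary. Then*
$$\Big(\sup_{B_R^+}u\Big)\Big(\inf_{B_{2R}^+}u\Big)^{p-1}\le C(n,p)\,R^{p-n}.$$

For $p=2$, inequalities of this type go back to Schoen and to Li–Zhang [11].

### The method

As in [16, 20, 6, 24], an integral identity controls a trace-free tensor $E$ that vanishes on bubbles. An ordinary cutoff produces an error linear in $E$, and estimating it requires upper bounds on $u$. The whole-space proof in [23] uses a maximum principle for an auxiliary function $P$ instead. When $c\ne0$, the conormal derivative of $P$ has no evident sign.

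We attach to a point $x$ the bubble that agrees with $u$ to first order at $x$, and we evaluate the cutoff at the *centre* of that bubble. The derivative of the centre is linear in $E$. Wherever $u$ concentrates, the cutoff error is therefore quadratic in $E$ and can be absorbed. For $d\le0$ the centre may degenerate, and a Hardy inequality controls the set where this happens.

## 2. Preliminaries

Until Section 7, we are in the setting of Theorem 1 or Theorem 2. In the latter, $\Omega$ must be unbounded, as the test function $1$ shows. Unless stated otherwise, constants $C$ depend only on $n,p,H,c,d$.

We use the following standard facts.

- **(S1)** Solutions of (1) are bounded on bounded sets. So are solutions with bounded right side and zero conormal data. This is Moser iteration; the proofs in [24, §4] and [6, §2] are local.
- **(S2)** A bounded weak solution of $\operatorname{div}a(\nabla w)=f\in L^\infty$ is locally $C^{1,\beta}$, with estimates. This holds up to a smooth boundary portion on which $a(\nabla w)\cdot\nu$ is a Hölder function of $w$ [21, 13]. For smooth data, Schauder theory makes $w$ smooth, up to that portion, wherever $\nabla w\ne0$.
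- **(S3)** Nonnegative functions with $|\operatorname{div}a(\nabla u)|\le Ku^{p-1}$ satisfy the interior Harnack inequality. Nonnegative $p$-superharmonic functions satisfy the weak Harnack inequality [19, 22].

In particular $u>0$ in $\Omega$. Let $F=H_0^q/q$, the Legendre transform of $H^p/p$. Then
$$\nabla F(a(\xi))=\xi,\qquad a(\xi)\cdot\xi=H(\xi)^p=qF(a(\xi)).$$
Set
$$\kappa=\frac d{p^*},\qquad v=\alpha u^{-1/\alpha},\qquad X=a(\nabla v)=-u^{1-p_*}a(\nabla u),\qquad P=\frac{\kappa+F(X)}v .$$
By direct computation, (1) is equivalent to
$$\operatorname{div}X=nP\ \text{ in }\Omega,\qquad X\cdot\nu=-c\ \text{ on }\partial\Omega. \tag{2}$$
For $\lambda\neq0$, the function
$$\lambda^{-1}\big(\kappa+F(\lambda(x-y))\big) \tag{3}$$
has $X=\lambda(x-y)$ and $P=\lambda$. It therefore solves the interior equation wherever it is positive. Since $\Lambda=\kappa+\min_{\xi_n\ge c}F(\xi)$, the bubbles listed in Theorems 1 and 2 are solutions.

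**Lemma 4.** *Let $\overline{B_\varrho(y)}\subset\Omega$, $\lambda>0$ and $\lambda\varrho\ge c_-$. Put $\bar v=\lambda^{q-1}F(x-y)-\kappa_-/\lambda$. If $v\le\bar v$ on $\partial B_\varrho(y)$, then $v\le \bar v$ in $\Omega\setminus B_\varrho(y)$.*

*Proof.* By homogeneity, $\bar v>0$ outside the ball. By (3), $\bar u=(\alpha/\bar v)^\alpha$ satisfies $-\operatorname{div}a(\nabla\bar u)=-d_-\bar u^{p^*-1}$ there. Convexity gives $(x-y)\cdot\nu\ge\varrho$ on $\partial\Omega$, so $a(\nabla\bar u)\cdot\nu\le-c_-\bar u^{p_*-1}$.

Test both equations with $\varphi=(\bar u-u-\varepsilon)_+$, extended by zero inside the ball. Its support is bounded. We obtain $\int(a(\nabla\bar u)-a(\nabla u))\cdot\nabla\varphi\le0$, so $\varphi=0$. Let $\varepsilon\to0$. ∎

Taking $\lambda$ large gives a constant $C_u$, depending on $u$, such that
$$v(x)\le C_u(1+|x|)^q\quad\text{in }\Omega. \tag{4}$$
With (S1), this shows that $v$ and $1/v$ are bounded on bounded sets.

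## 3. The integral inequality

The inequality of this section is of Obata–Serrin–Zou type [16, 20]. The treatment of regularity is in the spirit of [5, 6]. We give proofs because our cutoff will only be in $W^{1,2}\cap L^\infty$. We write $(DY)_{ij}=\partial_jY_i$, and $\operatorname{tr}M^2$ means the trace of $M^2$.

**Lemma 5** (Reilly's inequality). *Let $\mathcal O$ be open and convex. Let $Y\in W^{1,2}(\mathcal O;\mathbb R^n)$ have bounded support, with $Y\cdot\nu=0$ on $\partial\mathcal O$. Then $\int\operatorname{tr}(DY)^2\le\int(\operatorname{div}Y)^2$.*

*Proof.* For smooth $\varphi$ vanishing near $\partial\mathcal O$, integration by parts gives
$$\int\varphi\,\big[(\operatorname{div}Y)^2-\operatorname{tr}(DY)^2\big]=-\int\big[2(\operatorname{div}Y)\,Y\cdot\nabla\varphi+D^2\varphi(Y,Y)\big].$$
Assume $0\in\mathcal O$, and let $\mu$ be the Minkowski functional of $\mathcal O$. Take $\varphi=h((1-\mu)/\varepsilon)$, where $h$ is smooth and nondecreasing, $h=0$ on $(-\infty,1]$ and $h=1$ on $[2,\infty)$. More precisely, mollify $\mu$, discard the nonnegative term containing $D^2\mu$, and pass to the limit. The left side is then at least
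$$-C\int_{\mathcal O_\varepsilon}\big(|DY|^2+\varepsilon^{-2}|Y\cdot\nabla\mu|^2\big),\qquad \mathcal O_\varepsilon=\{1-2\varepsilon<\mu<1\}.$$

The vector $\nabla\mu$ is constant along rays from $0$ and parallel to $\nu$ on $\partial\mathcal O$. So $Y\cdot\nabla\mu$ vanishes at the boundary end of almost every ray. The one-dimensional Poincaré inequality bounds the last integral by a fixed multiple of $\int_{\mathcal O_\varepsilon}|DY|^2$, which tends to $0$. ∎

Applying the lemma to $\psi Y$ and expanding gives
$$\int\psi^2\big[\operatorname{tr}(DY)^2-(\operatorname{div}Y)^2\big]+\int\nabla(\psi^2)\cdot\big[DY\,Y-(\operatorname{div}Y)Y\big]\le0. \tag{5}$$

We need two algebraic facts. Let $Z=a(\nabla w)$, with $w$ smooth and $\nabla w\neq0$. Then $DZ=A\,D^2w$, where $A=Da(\nabla w)$ is symmetric and positive definite with bounded condition number. For $t\in\mathbb R$, the matrix $A^{-1/2}(DZ-tI)A^{1/2}$ is symmetric. Also $A\nabla w=(p-1)Z$, so $\nabla(F(Z))=(p-1)D^2w\,Z$. Hence
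$$|DZ-tI|^2\le C\operatorname{tr}(DZ-tI)^2,\qquad \nabla(F(Z))\cdot DZ\,Z\ge0. \tag{6}$$

Throughout, $\vartheta(t)=\min\{1,(t-1)_+\}$.

**Lemma 6.** *$X\in W^{1,2}\cap L^\infty(\Omega\cap B_R)$ for every $R$.*

*Proof. Step 1.* Let $\mathcal O$ be convex and let $B$ be a ball. Suppose that $Z=a(\nabla w)$ is continuous on $\overline{\mathcal O}\cap B$ and smooth where $Z\ne0$. Suppose also that $|\operatorname{div}Z|\le K$, and that $Z\cdot\nu=0$ on $\partial\mathcal O\cap B$.

Put $\sigma=F(Z)$. Use (5) for $Z$ with $\psi=\eta\,g(\sigma)$, where $\eta\in C_c^\infty(B)$ and $g\ge0$ is nondecreasing, locally Lipschitz and zero near $0$. By (6), the bound $|Z||\nabla\sigma|\le C\sigma|DZ|$ and Young's inequality,
$$\int\eta^2g^2|DZ|^2\le C\int\Big[K^2\eta^2\big(g^2+\sigma^2g'^2\big)+|\nabla\eta|^2|Z|^2g^2\Big]. \tag{7}$$
Take $g=\vartheta(\sigma/\varepsilon)$ and let $\varepsilon\to0$. This shows that $\eta\,DZ\in L^2(\{Z\ne0\})$. The fields $\vartheta(\sigma/\varepsilon)Z$ are then locally bounded in $W^{1,2}$ and converge to $Z$. Thus $Z\in W^{1,2}_{\rm loc}(\overline{\mathcal O}\cap B)$, and (7) holds without requiring $g$ to vanish near $0$.

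Let $z=\max\{\sigma,1\}^{1/q}$ and take $g=z^{k-1}$, $k\ge1$. We get
$$\int\eta^2|\nabla z^k|^2\le Ck^4\int(K^2\eta^2+|\nabla\eta|^2)z^{2k}.$$
Moser iteration, followed by (7) with $g=1$, bounds $Z$ in $L^\infty\cap W^{1,2}(\mathcal O\cap\frac12B)$. The bound depends only on $K$, $B$, $\|Z\|_{L^1}$ and the Sobolev constant of $\mathcal O\cap B$.

*Step 2: $c\ne0$.* By (S2), $X$ is continuous on the closed half-space. Since $X_n=c$ on the boundary, $X$ is nonzero, hence smooth, near the boundary. In the interior, apply Step 1 with $w=v$.

*Step 3: $c=0$.* Fix a large ball $B$. Exhaust $\Omega$ by smooth bounded convex sets $\Omega_j$, and put $\mathcal O_j=\Omega_j\cap2B$. For large $j$, the sets $\mathcal O_j\cap B$ and $\mathcal O_j\setminus B$ each contain a fixed ball. The Sobolev, Poincaré and extension constants of $\mathcal O_j$ and $\mathcal O_j\cap B$ are therefore uniform.

Choose smooth, uniformly bounded $f_j$ converging a.e. to $d\,u^{p^*-1}$ on $\Omega\cap2B$. Let $w_j$ minimize $\int_{\mathcal O_j}(H(\nabla w)^p/p-f_jw)$ among functions equal to $u$ on $\mathcal O_j\setminus B$. The $w_j$ are bounded in $W^{1,p}$. By (S1) and (S2), Step 1 applies to them, uniformly in $j$.

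Extend $w_j-u$ to a bounded sequence in $W_0^{1,p}(2B)$, and use it to test the equations of $w_j$ and $u$. Since $|(\Omega\cap2B)\setminus\mathcal O_j|\to0$,
$$\int_{\mathcal O_j}(a(\nabla w_j)-a(\nabla u))\cdot\nabla(w_j-u)\to0 .$$
So $\nabla w_j\to\nabla u$ a.e. along a subsequence, and $a(\nabla u)\in W^{1,2}\cap L^\infty(\Omega\cap\frac12B)$. The same holds for $X=-u^{1-p_*}a(\nabla u)$. ∎

Define
$$E=DX-PI,\qquad L=1+|X| .$$
By (2), $\operatorname{tr}E=0$. Almost everywhere on $\{X=0\}$ we have $DX=0$, hence $P=0$ and $E=0$. So (6) gives $|E|^2\le C\operatorname{tr}E^2$ a.e. Differentiating $vP=\kappa+F(X)$ gives
$$v\nabla P=E^T\nabla v. \tag{8}$$

**Proposition 7.** *If $\eta=\psi^2$, where $\psi\in W^{1,2}\cap L^\infty(\Omega)$ has bounded support, then*
$$\int_\Omega v^{1-n}|E|^2\eta\le C\int_\Omega v^{1-n}|E|\,L\,|\nabla\eta| . \tag{9}$$

*Proof.* In both settings, $Y=X-ce_n$ satisfies $Y\cdot\nu=0$ and $DY=E+PI$. Put $\phi=v^{1-n}\eta$. Inequality (5), with $\phi$ in place of $\psi^2$, reads
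$$\int\phi\big(\operatorname{tr}E^2-n(n-1)P^2\big)+\int\nabla\phi\cdot\big(EY-(n-1)PY\big)\le0 .$$
Adding $(n-1)\int\operatorname{div}(\phi PY)=0$ gives
$$\int\phi\big(\operatorname{tr}E^2+(n-1)Y\cdot\nabla P\big)+\int\nabla\phi\cdot EY\le0 .$$
By (8), the term containing $\nabla P$ cancels the term in which $v^{1-n}$ is differentiated. What remains is $\int v^{1-n}(\eta\operatorname{tr}E^2+\nabla\eta\cdot EY)\le0$. ∎

## 4. The cutoff

In Sections 4 and 5 we assume that either $d>0$, or $\Omega=\mathbb R^n_+$ and $d\le0<\Lambda$. Put
$$\tau=vP=\kappa+F(X),\qquad \tau_0=\begin{cases}\kappa/2,&d>0,\\ \Lambda/4,&d\le0.\end{cases}$$
Note that
$$L^q\le C\tau\ \text{ on }\{\tau\ge\tau_0\},\qquad L\le C\ \text{ on }\{\tau\le2\tau_0\},\qquad |\nabla v|\le CL^{q-1}. \tag{10}$$
Fix $R\ge1$, and set $m=2n$ and $r(x)=(R-|x|)_+$. Define
$$J=\int_\Omega r^mv^{1-n}|E|^2<\infty,\qquad S_\varepsilon=\{\tau<2\tau_0,\ v<\varepsilon r\}.$$
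If $d>0$, then $\tau\ge2\tau_0$ everywhere and $S_\varepsilon$ is empty.

**Proposition 8.** *For every $\varepsilon\in(0,1)$,*
$$J\le C_{u,\varepsilon}\,R^{\,m-\min\{1,\gamma\}}+C\int_{S_\varepsilon}r^{m-2}v^{1-n}.$$
*Neither constant depends on $R$, and $C$ does not depend on $\varepsilon$.*

*Proof.* For $\theta\in(0,\frac12)$, to be chosen, define
$$\chi=\vartheta\Big(\frac{\theta rP}{L}\Big)\,\vartheta\Big(\frac{\tau}{\tau_0}\Big),\qquad T(x)=x-\chi\frac XP,\qquad \zeta=(R-|T|)_+ ,$$
with $T(x)=x$ where $\chi=0$. Where $\chi=1$, the point $T(x)$ is the centre of the osculating bubble.

On $\{\chi>0\}$ we have
$$P>0,\qquad L/P\le\theta r,\qquad \tau\ge\tau_0. \tag{11}$$
In particular, the denominator $P$ in the definition of $T$ may be replaced by $\max\{P,1/(\theta R)\}$. By Lemma 6, $\zeta\in W^{1,2}\cap L^\infty(\Omega)$. Also $|T-x|\le\theta r$, so
$$r/2\le\zeta\le2r .$$

We now estimate $DT$, with constants independent of $\theta$. On $\{\chi>0\}$, (8), (10) and (11) give
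$$\frac{|\nabla P|}P=\frac{|E^T\nabla v|}{\tau}\le C\frac{|E|}L,\qquad \frac{|\nabla\tau|}\tau+\frac{|\nabla L|}L\le C\frac{P+|E|}L,\qquad\frac{|\nabla r|}r\le\frac PL .$$
Hence $L|\nabla\chi|\le C(P+|E|)$ there. Moreover $\nabla\chi=0$ a.e. on $\{\chi=1\}$. Since $DX=PI+E$,
$$DT=(1-\chi)I-\chi\Big(\frac EP-\frac{X\otimes\nabla P}{P^2}\Big)-\frac{X\otimes\nabla\chi}P$$
on $\{\chi>0\}$, while $DT=I$ a.e. on $\{\chi=0\}$. It follows that
$$|DT|\le C\mathbf 1_{\{\chi<1\}}+C\frac{|E|}P\mathbf 1_{\{\chi>0\}}.$$
By (11), we obtain the key estimate
$$L|\nabla\zeta|\le C\theta r|E|+CL\,\mathbf 1_{\{\chi<1\}} . \tag{12}$$

Take $\eta=\zeta^m$ in (9). Then
$$J\le C\theta J+C\int_{\{\chi<1\}}r^{m-1}v^{1-n}|E|L .$$
Fix $\theta$ with $C\theta\le\frac12$. The Cauchy–Schwarz inequality gives
$$J\le C\int_{\{\chi<1\}}r^{m-2}v^{1-n}L^2 . \tag{13}$$

On $S_\varepsilon$ we have $L\le C$, which gives the last term in the proposition. On the remaining set $N=(\{\chi<1\}\cap B_R)\setminus S_\varepsilon$, we claim that
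$$L^{q-1}\le C_\varepsilon\,v/r .$$
Indeed, if $\tau\ge2\tau_0$, then $\chi<1$ forces $\theta rP<2L$, so $L^q\le CvP\le CLv/r$. If $\tau<2\tau_0$, then $L\le C$ and $v\ge\varepsilon r$.

Since $L\geq1$ and $(q-1)(p-1)=1$, it follows that on $N$
$$v\ge r/C_\varepsilon,\qquad r^{m-2}v^{1-n}L^2\le C_\varepsilon\,r^{m-2p}v^{2p-n-1}.$$
If $2p\le n+1$, the last expression is at most $C_\varepsilon r^{m-n-1}$, whose integral is at most $C_\varepsilon R^{m-1}$. If $2p>n+1$, then (4) bounds its integral by
$$C_{u,\varepsilon}R^{\,m-2p+n+q(2p-n-1)}=C_{u,\varepsilon}R^{m-\gamma}.\qquad∎$$

## 5. The degenerate set

In this section $\Omega=\mathbb R^n_+$ and $d\le0<\Lambda$, so $c>0$. Write $x=(x',t)$.

**Lemma 9.** *For $0\le t'\le t$,*
$$t\le Cv(x',t),\qquad t|\nabla v(x',t)|\le Cv(x',t),\qquad v(x',t')\le Cv(x',t).$$

*Proof.* Problem (2) is invariant under horizontal translations and under $v\mapsto v(t\,\cdot)/t$. We may therefore assume $(x',t)=e_n$. Let $V=v(e_n)$.

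Suppose first that $d<0$, and let $y_n\ge\frac14$. Take (3) with a fixed $\lambda<0$, so large in modulus that its positivity set is compactly contained in $B_{1/4}(y)$. The corresponding solution of the interior equation in (1) tends to $+\infty$ at the boundary of that set. Since $d<0$, comparison shows that it dominates $u$. Hence $v(y)\ge\kappa/\lambda>0$, and in particular $V\ge1/C$.

For every $d\le0$ we thus have $|d|u^{p^*-p}\le C$ in $B_{3/4}(e_n)$. By (S3) and (S2), $v+|\nabla v|\le CV$ on $B_{1/2}(e_n)$. This proves the second inequality.

Apply Lemma 4 with $y=e_n$, $\varrho=\frac12$ and $\lambda^{q-1}=KV$, where $K$ is a large constant. Its hypotheses hold because $c_-=0$, and either $\kappa=0$ or $V\ge1/C$. We get $v\le CV$ in $B_2^+$, which proves the third inequality.

It remains to show that $V\ge1/C$ when $d=0$. Test (1) with $\eta^pu^{1-p}$, where $0\le\eta\in C_c^\infty(B_2)$. Young's inequality gives
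$$c\int_{\partial\Omega}\eta^pu^{p_*-p}\le C\int|\nabla\eta|^p. \tag{14}$$
So $\inf_{B_2^+}u\le C$, and hence $1/C\le\sup_{B_2^+}v\le CV$. ∎

**Proposition 10.** $\displaystyle\int_{S_\varepsilon}r^{m-2}v^{1-n}\le C\varepsilon^2J$.

*Proof.* Consider
$$\omega=tP-X_n+c .$$
This function is continuous up to the boundary and vanishes there. It is absolutely continuous on almost every vertical line. By (8) and Lemma 9,
$$|\partial_n\omega|=\Big|\frac{t\,(E^T\nabla v)_n}{v}-E_{nn}\Big|\le C|E| .$$

On the boundary $X_n=c$, so $\tau\ge\Lambda$. If $(x',t)\in S_\varepsilon$, then $\tau(x',t)<\Lambda/2$. Hence $\tau(x',t_1)=\Lambda/2$ for some $t_1\in(0,t)$. At that point $P>0$ and
$$X_n\le H(e_n)H_0(X)=H(e_n)\big(q(\tfrac\Lambda2-\kappa)\big)^{1/q}=:c'<c .$$
Thus $\omega(x',t_1)\ge c-c'$. For almost every $(x',t)\in S_\varepsilon$ we conclude that
$$1\le C\int_0^t|E|(x',t')\,dt' .$$

Let $G=r^{m/2}v^{(1-n)/2}|E|$, so that $\int G^2=J$. For $t'\le t$ we have $r(x',t')\ge r(x',t)$ and $v(x',t')\le Cv(x',t)$. On $S_\varepsilon$ we also have $t\le Cv\le C\varepsilon r$. Therefore, a.e. on $S_\varepsilon$,
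$$r^{m-2}v^{1-n}\le\frac C{r^2}\Big(\int_0^tG\,dt'\Big)^2\le C\varepsilon^2\Big(\frac1t\int_0^tG\,dt'\Big)^2 .$$
Integrate, using Hardy's inequality on each vertical line. ∎

## 6. Proofs of Theorems 1 and 2

**Theorem 1(1) and Theorem 2.** Apply Proposition 8. If $d\le0$, fix $\varepsilon$ small and absorb the last term by Proposition 10. Since $r\ge R/2$ on $B_{R/2}$, we obtain
$$\int_{\Omega\cap B_{R/2}}v^{1-n}|E|^2\le C_uR^{-\min\{1,\gamma\}} .$$
Letting $R\to\infty$ gives $E=0$. By (8), $P$ is a constant $\lambda$. This constant is positive: if $d>0$ then $\tau>0$ everywhere, and otherwise $\tau\ge\Lambda>0$ on the boundary.

Hence $X=\lambda(x-x_0)$ for some $x_0$, and $v=(\kappa+F(X))/\lambda$. That is, $u=U_{\lambda,x_0}$.

In the half-space, the boundary condition says $\lambda x_0\cdot e_n=-c$. In Theorem 2 it says $(x-x_0)\cdot\nu=0$ at almost every boundary point. The set $\overline\Omega$ is the intersection of its supporting half-spaces at these points, and each of them has $x_0$ on its boundary. So $\Omega-x_0$ is invariant under dilations. ∎

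**Theorem 1(2).** Choose $b\in\mathbb R^n$ with $b_n\ge c$ and $\kappa+F(b)=\Lambda<0$. Then $(X-b)\cdot\nu\ge0$ on the boundary, and
$$-\operatorname{div}\big(v^{-n}(X-b)\big)=nv^{-n-1}\Big(\frac{H(\nabla v)^p}p-b\cdot\nabla v-\kappa\Big)\ge\frac1Cv^{-n-1}L^q .$$
The inequality holds because the bracket is at least $-\Lambda$ and grows like $|\nabla v|^p$.

Multiply by $r^m$ and integrate. Since $q>(n+1)/n$, Young's inequality gives
$$\int r^mv^{-n-1}L^q\le C\int r^{m-1}v^{-n}L\le\frac12\int r^mv^{-n-1}L^q+C\int r^{m-n-1}.$$
Thus $\int_{B_{R/2}^+}v^{-n-1}\le C/R$ for all $R\geq1$, which is impossible. ∎

## 7. Proof of Theorem 3

We combine Theorem 1 with a Pohozaev argument at the first scale where the solution departs from a bubble. The interior version of this scheme appears in [23], which builds on work of Qin and Zhang.

Take $R=1$, and extend all functions evenly across $\{x_n=0\}$. Then $u$ is $p$-superharmonic in $B_3$, and we may assume $u>0$. We use two local estimates.

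- **(a)** If $u\le\varrho^{-\alpha}$ on $B_{2\varrho}(y)$, then $u\ge u(y)/C$ and $\varrho|\nabla u|\le Cu(y)$ on $B_\varrho(y)$. After rescaling, this is the Harnack inequality for a conormal condition $fu^{p-1}$ with bounded $f$ (Moser iteration, as in [24, §2.2]), together with (S2).
- **(b)** $u(x)\le Cx_n^{-\alpha}$ in $B_2^+$. Indeed, (S3) gives $u\ge u(x)/C$ on $B_{x_n/8}(x)$, and then on $B_{x_n/8}((x',0))$. Apply (14) on the second ball.

**Step 1: blow-up.** Suppose the theorem fails along a sequence $\tilde u_k$. Let $i_k=\inf_{B_2}\tilde u_k$, which is bounded by (b). Let $x_k\in\overline{B_2^+}$ maximize $(2-|x|)^{n-p}\tilde u_k$. Put
$$\delta_k=2-|x_k|,\qquad M_k=\tilde u_k(x_k),\qquad\ell_k=M_k^{-1/\alpha},\qquad R_k=\frac{\delta_k}{4\ell_k}.$$
Then $\delta_k^{n-p}M_ki_k^{p-1}\to\infty$. Since $\alpha<n-p$, this implies $R_k\to\infty$. By (b), $x_k\cdot e_n\le C\ell_k$.

The functions $u_k(x)=\tilde u_k((x_k',0)+\ell_kx)/M_k$ solve the same problem and take the value $1$ in a fixed ball. They satisfy
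$$u_k\le2^{n-p}\ \text{ on }B_{R_k},\qquad R_k^\gamma\inf_{B_{R_k}}u_k\to\infty .$$
By (S2) and Theorem 1, a subsequence converges in $C^1_{\rm loc}(\overline{\mathbb R^n_+})$ to a bubble $U=A|x-x_0|^{-\gamma}$. Put $\Gamma=A|x|^{-\gamma}$.

Let $r_k\le R_k$ be the largest radius such that $u_k\le2U$ on $B_{r_k}$. Then $r_k\to\infty$ and $r_k/R_k\to0$. There is a point $z_k$ with $|z_k|=r_k$ and $u_k(z_k)=2U(z_k)$.

Write $f^{[\rho]}(x)=\rho^\gamma f(\rho x)$. This scaling multiplies the boundary coefficient by $1/\rho$. So a subsequence of $u_k^{[r_k]}$ converges to a function $w\le2\Gamma$ that is $p$-harmonic in $B_1\setminus\{0\}$. The convergence is locally $C^1$ up to the flat boundary.

Given $\varepsilon>0$, comparison gives $u_k\ge(1-\varepsilon)A(|x|^{-\gamma}-R_k^{-\gamma})$ outside a fixed ball, for large $k$. Hence $w\ge\Gamma$.

**Step 2: $w>\Gamma$.** We claim that, for some fixed small $t>0$ and all large $k$,
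$$(tr_k-|y-z_k|)^\alpha u_k(y)\le1\quad\text{for } y\in B_{tr_k}(z_k).$$
If not, let $y$ maximize the left side, and put $\varrho=\frac14u_k(y)^{-1/\alpha}$. Then $1/C\le\varrho\le tr_k$, and $u_k\le\varrho^{-\alpha}$ on $B_{2\varrho}(y)$. By (a), $u_k\ge\varrho^{-\alpha}/C$ on $B_\varrho(y)$. Since $\gamma>\alpha$, comparison with the fundamental solution centred at $y$ gives
$$u_k(z_k)\ge C^{-1}\varrho^{\gamma-\alpha}\big((tr_k)^{-\gamma}-(R_k/2)^{-\gamma}\big)\ge C^{-1}(tr_k)^{-\gamma}.$$
For small $t$ this contradicts $u_k(z_k)=2U(z_k)$, which proves the claim.

By (a), the functions $u_k^{[r_k]}$ are uniformly Lipschitz on $B_{t/4}(z_k/r_k)$. Their values at the centres tend to $2A$, so $w\not\equiv\Gamma$. Since $\nabla\Gamma\ne0$, the difference $w-\Gamma$ solves a linear, locally uniformly elliptic equation. The strong maximum principle gives $w>\Gamma$ in $B_1\setminus\{0\}$.

**Step 3: the Pohozaev identity.** Let $S$ be the upper unit hemisphere, and let $f_r$ denote the radial derivative. Define
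$$\mathcal F(f)=\int_S|\nabla f|^{p-2}f_r,\qquad \mathcal P(f)=\int_S\Big((f_r+\alpha f)|\nabla f|^{p-2}f_r-\frac{|\nabla f|^p}p\Big).$$
For a $p$-harmonic function $u$, the field $(x\cdot\nabla u+\alpha u)a(\nabla u)-\frac1p|\nabla u|^px$ is weakly divergence free, by inner and outer variations of the energy. Under our boundary condition, its normal component on $\{x_n=0\}$ is $\operatorname{div}_{x'}(x'u^{p_*})/p_*$. Hence
$$\mathcal F(u_k^{[\rho]})=-\int_{|x'|<\rho}u_k^{p_*-1}(x',0)\,dx',\qquad \mathcal P(u_k^{[\rho]})=-\frac1{p_*\rho}\int_{\partial S}\big(u_k^{[\rho]}\big)^{p_*}.$$
Replace $\rho$ by $\rho r_k$, with $\rho<1$, and let $k\to\infty$. Using $u_k\le2U$ and dominated convergence, we get
$$\mathcal F(w^{[\rho]})=-\int_{\mathbb R^{n-1}}U^{p_*-1}=\mathcal F(\Gamma),\qquad\mathcal P(w^{[\rho]})=0=\mathcal P(\Gamma). \tag{15}$$

By Kichenassamy–Véron [8, Theorem 1.1], if $w$ is $p$-harmonic in a punctured ball and $w/\Gamma$ is bounded, then $w/\Gamma$ has a limit at $0$. So $w^{[\rho]}$ converges in $C^1_{\rm loc}(\mathbb R^n\setminus\{0\})$ to a multiple of $\Gamma$ as $\rho\to0$. By the first identity in (15), the limit is $\Gamma$.

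Let $h=w^{[\rho]}-\Gamma>0$ and $\varepsilon=h(e_n)$, so that $\varepsilon\to0$. Near $S$, the function $h$ solves a uniformly elliptic linear equation in divergence form, with uniformly Hölder coefficients. The Harnack and Schauder estimates give $h\ge\varepsilon/C$ and $h+|\nabla h|\le C\varepsilon$ on $S$.

Expanding the first identity in (15) about $\Gamma$ gives $\int_Sh_r=O(\varepsilon^2)$. Expanding the second then gives
$$\alpha(\gamma A)^{p-1}\int_Sh=O(\varepsilon^2).$$
This contradicts $h\ge\varepsilon/C$. ∎
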